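\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\ALG}{ALG}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\tri}{tri}
\DeclareMathOperator{\core}{core}
\newcommand{\BST}{\mathrm{BST}}

\title{Dynamic optimality holds for planar search graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The dynamic optimality conjecture asks for an online binary search tree whose cost on every access sequence is within a constant factor of the best offline tree. We prove this statement when the tree is allowed to be a plane graph of bounded degree. One deterministic online algorithm is constant-competitive against all offline algorithms in this larger model, and hence against all binary search trees, with every pointer move and every structural change charged. The conjecture for trees themselves remains open.

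The algorithm maintains a triangulated disc and cuts it open along a shortest path at each access. The analysis glues this disc to the offline graph and reads the resulting sphere as a right-angled hyperbolic polyhedron, whose volume is the potential. An offline operation adds only a constant to the volume. A cut adds no volume, but it creates one new vertex for every vertex on the path, and the number of vertices is at most linear in the volume.
\end{abstract}

\section{Introduction}\label{sec:introduction}
A binary search tree serves an access by walking from its root to the requested key, and it may rearrange itself by rotations on the way. Sleator and Tarjan~\cite{ST85} conjectured in 1985 that splay trees serve every access sequence within a constant factor of the best tree that knows the sequence in advance. It is still unknown whether any online tree has this property, which is called \emph{dynamic optimality}. Now that Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26} have proved the $k$-server conjecture, this is arguably the most prominent question left from the first years of competitive analysis.

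The best published competitive ratio on $n$ keys is $O(\log\log n)$, first achieved by Tango trees~\cite{DHIP07}. Sublogarithmic ratios were recently proved for splay trees~\cite{CHH26} and for the Greedy algorithm~\cite{GPSW26}, and Greedy is now known to match the ratio of Tango trees~\cite{Lew26}. Constant ratios have been obtained by changing the problem in one of two ways. The first restricts the offline opponent, for example to certain skip lists and B-trees~\cite{BDL08} or to weight-balanced trees~\cite{IP26}. The second stops charging the online algorithm for restructuring: Blum, Chawla and Kalai~\cite{BCK03} achieve a constant ratio when its rotations are free.

We change the problem in a third way, which charges for all restructuring and makes the opponent stronger. We allow the tree to have cycles, as long as it stays planar and its degrees stay bounded. We show that dynamic optimality holds in this model. To our knowledge, it is the first model that contains all binary search trees, charges for restructuring, and is known to admit a constant-competitive algorithm.

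\subsection{Preliminaries and our result}
Fix a sufficiently large constant $c$. The constants in $O(\cdot)$ depend only on $c$. A \emph{search graph} for the keys $1,\dots,n$, where $n\ge2$, is a connected multigraph of maximum degree at most $c$, drawn without crossings in a closed disc. It meets the boundary circle in exactly $n+1$ nodes of degree one. These are the \emph{terminals} $0,1,\dots,n$, in cyclic order, and terminal $0$ is the \emph{root}.

An algorithm has one pointer, which is placed on the root when an access begins. It has two operations, each of cost one.
\begin{enumerate}
\item Move the pointer along an edge.
\item Make a \emph{local change}. Choose a closed disc that contains the pointer and avoids the boundary circle, whose own boundary avoids the nodes and crosses edges transversally. The drawing inside it must be connected and have at most $c$ nodes. Replace this drawing by another connected drawing with at most $c$ nodes and the same crossing points, respecting the degree bound. Put the pointer on any of the new nodes.
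\end{enumerate}
During an access to key $x$, the pointer must visit terminal $x$. The cost of serving $\sigma=(x_1,\dots,x_m)$ is the number of operations plus the number of nodes of the initial graph, which the algorithm chooses. Let $\OPT(\sigma)$ be the least possible cost. An online algorithm serves $x_t$ without knowing the later accesses. As in the tree model, the computation that selects the operations is not charged.

A binary search tree becomes a search graph when we attach terminal $0$ above its root and terminal $x$ between the two subtrees of the node holding $x$. A rotation is then a local change on two nodes. Thus $\OPT(\sigma)=O(\OPT_{\BST}(\sigma)+n)$, where $\OPT_{\BST}$ is the offline optimum for trees, with any initial tree.

\begin{theorem}\label{thm:main}
There is a deterministic online algorithm on search graphs whose cost on every access sequence $\sigma$ satisfies
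\[
\ALG(\sigma)=O(\OPT(\sigma))=O(\OPT_{\BST}(\sigma)+n).
\]
Its operations can be computed in time polynomial in $n$ and $m$.
\end{theorem}

The theorem has consequences that do not mention search graphs. We derive them in the appendix.

\begin{corollary}\label{cor:uses}
There are deterministic online algorithms, running in polynomial time, for the following tasks.
\begin{enumerate}
\item Maintain $n$ elements of an abelian group, initially zero, under increments and prefix-sum queries at positions $\sigma$, with $O(\OPT_{\BST}(\sigma)+n)$ additions and subtractions.
\item Identify each key of $\sigma$ among $n$ sorted keys, with $O(\OPT_{\BST}(\sigma)+n)$ comparisons in total.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} falls short of the conjecture for trees. Our graph has cycles, it grows over time, and its nodes carry no keys that would steer a search by local comparisons. An online simulation of search graphs by trees with constant overhead would prove the conjecture, but we do not have one.

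\subsection{Overview of the proof}
The algorithm maintains a triangulated disc $S$ with the terminals on its boundary. At time $t$ it picks a shortest path $\pi_t$ in $S$ from the root to the requested key, with one tie-breaking rule. It cuts $S$ along this path, adds on each side a vertex adjacent to the whole path, and joins the two sides by a bridge of constant size. Let $|\pi_t|$ be the number of vertices on the path. Degrees in $S$ are unbounded, but standard techniques turn $S$ into a search graph at constant amortized overhead. The details are in the appendix.

\begin{lemma}[Path-length accounting]\label{lem:accounting}
The algorithm can be carried out on a search graph at cost $O(n+\sum_t|\pi_t|)$.
\end{lemma}

Fix an offline algorithm that starts with $k_0$ nodes and uses $k_t$ operations for access $t$. By Lemma~\ref{lem:accounting}, it suffices to find a potential $\Psi_t$ with
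\begin{equation}\label{eq:three}
\Psi_0=O(k_0),\qquad
\Psi_t-\Psi_{t-1}\le O(k_t),\qquad
\sum_{s\le t}|\pi_s|\le16\Psi_t+6.
\end{equation}

We encode the offline graph as a second triangulated disc and glue it to $S$ along the boundary. The resulting sphere has no short separating cycles other than the trivial ones. It therefore describes a polyhedron in hyperbolic space all of whose dihedral angles are right angles. The potential is the volume of this polyhedron. Section~\ref{sec:polyhedra} establishes the three properties of volume that we need.
\begin{enumerate}
\item The number of vertices of the sphere is at most linear in the volume.
\item Cutting along a cycle that has no local shortcuts does not increase the total volume.
\item Replacing $k$ triangles on the offline side by $O(k)$ others adds $O(k)$ to the volume.
\end{enumerate}

The offline algorithm reaches the requested key along a path of length $O(k_t)$. By the third property we can shorten this path to a constant length, at a price of $O(k_t)$. Together with $\pi_t$ it then forms a cycle. Section~\ref{sec:algorithm} shows that this cycle has no local shortcuts, whatever the offline graph is. The online update is a cut along this cycle, so by the second property it is free, however long $\pi_t$ may be. Section~\ref{sec:step} turns this into the middle inequality of~\eqref{eq:three}.

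We never show that a long cut lowers the potential. The cut doubles every vertex of $\pi_t$, and no vertex of $S$ is ever deleted. The last inequality of~\eqref{eq:three} thus follows from the first property.

\subsection{Related work}
\paragraph{Lower bounds for search trees.} Competitive trees are usually compared with the lower bounds of Wilber~\cite{Wil89} or their generalization by independent rectangles~\cite{DHIKP09}. Cao, Qi and Wang~\cite{CQW26} recently showed that Wilber's funnel bound is not tight. Our proof uses none of these bounds. It shows that $n+\sum_t|\pi_t|$ is, up to a constant factor, a lower bound on $\OPT_{\BST}(\sigma)+n$ and equal to $\OPT(\sigma)$.

\paragraph{Hyperbolic volume.} Sleator, Tarjan and Thurston~\cite{STT88} introduced the idea of gluing two triangulations into a sphere and bounding the number of rotations between them by a hyperbolic volume. They used it for the distance between two fixed trees. Cutting right-angled polyhedra along cycles, with volume controlled by the theorem of Agol, Storm and Thurston~\cite{AST07}, is due to Inoue~\cite{Ino08} in the compact case. Lemma~\ref{lem:cut} is a version that allows ideal vertices. The linear relation between volume and size is due to Atkinson~\cite{Atk09}. Lemma~\ref{lem:retriangulate} follows Agol's method~\cite{Ago03} of paying for local moves with ideal octahedra and then applying Dehn filling.

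\paragraph{Global potentials.} The proof of the $k$-server conjecture~\cite{CKZ26} lifts the state of the algorithm to a matrix on which a request acts in a simple way, and takes an invariant of the whole matrix as its potential. That outline was our starting point, although we use neither work functions nor determinants.

\section{From triangulated spheres to right-angled polyhedra}\label{sec:polyhedra}
Triangulations are simplicial unless we say otherwise. We write $|K|$ for the number of vertices of a triangulation $K$ and $\tri(K)$ for its number of triangles. The \emph{link} of an interior vertex is the cycle formed by its neighbors.

\subsection{Reduced spheres and their volumes}
A \emph{cusp} of a triangulated sphere is a vertex of degree four. The sphere is \emph{reduced} if
\begin{enumerate}[label=(R\arabic*)]
\item every $3$-cycle bounds a triangle, and all degrees are at least four;
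\item every induced $4$-cycle is the link of a cusp;
\item no two cusps are adjacent.
\end{enumerate}
We measure hyperbolic volume in units of the volume of the regular ideal octahedron. The following statement combines Andreev's theorem for right angles, in dual form, with Atkinson's lower bound.

\begin{theorem}[\cite{And70}; {\cite[Section~2]{Atk09}}]\label{thm:andreev}
For every reduced sphere $K$ there is a right-angled polyhedron $P_K$ of finite volume in hyperbolic $3$-space, unique up to isometry, with the following structure. Its faces are the vertices of $K$ other than cusps, and two faces share an edge when they are adjacent in $K$. Its ideal vertices are the cusps, and its finite vertices are the triangles of $K$ without a cusp. If it has $N_\infty$ ideal and $N_F$ finite vertices, its volume is at least $(4N_\infty+N_F-8)/32$.
\end{theorem}

Write $\vol(K)$ for the volume of $P_K$. By (R3), we have $4N_\infty+N_F=\tri(K)=2|K|-4$. Hence
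\begin{equation}\label{eq:size}
|K|\le16\vol(K)+6.
\end{equation}

To compare volumes we pass to manifolds by the usual reflection construction~\cite{Dav08}. Let $Y$ be an orientable $3$-manifold with corners, such as a polyhedron, whose ends have rectangles or annuli as cross-sections. Take one copy of $Y$ for each set of faces. Glue two copies along a face $F$ whenever their sets differ exactly in $F$. The result is an orientable manifold with torus ends, which we call the \emph{development} of $Y$. If $Y$ is hyperbolic, with totally geodesic faces meeting at right angles, then its development is hyperbolic. For $Y=P_K$, its fundamental group has finite index in the Coxeter group that has one involution for each face and in which adjacent faces commute. Any subset of these generators spans the Coxeter group of the subgraph it induces.

For an orientable $3$-manifold $M$ that is closed or has torus ends, let $\|M\|$ be its simplicial volume relative to the ends, multiplied by the volume of the regular ideal tetrahedron. We need only the following facts about it.

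\begin{theorem}[Gromov, Thurston, Soma~\cite{Gro82,Thu79,Som81}]\label{thm:norm}
If $M$ is complete hyperbolic of finite volume, then $\|M\|$ is its volume. The quantity $\|M\|$ is additive under disjoint unions and connected sums, vanishes on $S^2\times S^1$, is unchanged by cutting along incompressible tori, and does not increase under Dehn filling.
\end{theorem}

\begin{theorem}[Agol, Storm, Thurston {\cite[Theorem~9.1]{AST07}}]\label{thm:ast}
Let $M$ be an orientable complete hyperbolic $3$-manifold of finite volume, and let $\Sigma$ be a properly embedded essential surface in it. Cut $M$ along $\Sigma$, and let $M'$ be the double of the result along its new boundary. Then $\|M\|\ge\frac12\|M'\|$.
\end{theorem}

A two-sided surface in such a manifold is essential if its components are $\pi_1$-injective and have negative Euler characteristic. For $Y$ as above, let $\|Y\|$ be the value of $\|\cdot\|$ on its development, divided by the number of copies of $Y$. Then $\|P_K\|=\vol(K)$.

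\subsection{Cutting along a taut cycle}
An induced cycle $\gamma$ of length at least six in $K$ is \emph{taut} if it has the following property: whenever a vertex $u\notin\gamma$ has two nonadjacent neighbors on $\gamma$, they are at distance two along $\gamma$, and $u$ is not a cusp. The cycle divides $K$ into two discs. To \emph{cut} along $\gamma$ is to separate these discs and complete each to a sphere by one new vertex, its \emph{cap}, joined to all of $\gamma$.

\begin{lemma}[Cuts are free]\label{lem:cut}
Cutting a reduced sphere $K$ along a taut cycle gives two reduced spheres $K_1,K_2$ with
\[
\vol(K_1)+\vol(K_2)\le\vol(K).
\]
Every copy of a cusp of $K$ is again a cusp.
\end{lemma}
\begin{proof}
Since $\gamma$ is induced, each of its vertices has a neighbor strictly inside each disc. So all degrees in $K_1$ are at least four. A cusp on $\gamma$ has exactly one such neighbor on each side, which proves the last assertion. Let $z$ be the cap of $K_1$. A $3$-cycle through $z$ uses an edge of $\gamma$. Any other $3$-cycle has a vertex off $\gamma$ and bounds a triangle of $K$ on the same side. This proves (R1).

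An induced $4$-cycle through $z$ has the form $z,a,u,b$ with $a,b\in\gamma$ and $u\notin\gamma$. By tautness, $\gamma$ contains a path $a,w,b$. If $u$ were not adjacent to $w$, then $a,w,b,u$ would be the link of a cusp of $K$. That cusp would lie off $\gamma$ and be adjacent to $a$ and $b$, contrary to tautness. So $u$ is adjacent to $w$, and by (R1) the $4$-cycle is the link of $w$ in $K_1$.

An induced $4$-cycle avoiding $z$ is the link of a cusp of $K$. This cusp is not on $\gamma$, since its link would then leave the first disc. It is not strictly inside the second disc, since its link would then lie in $\gamma$. So it is a cusp of $K_1$ with the same link, and (R2) holds.

For (R3), note that $z$ is not a cusp and that degrees off $\gamma$ are unchanged. Suppose $w\in\gamma$ is a cusp of $K_1$. It has exactly one neighbor $u$ strictly inside the disc, and $u$ is adjacent to both neighbors of $w$ on $\gamma$. By tautness $u$ is not a cusp. If a neighbor of $w$ on $\gamma$ were also a cusp, then $u$ would be adjacent to four consecutive vertices of $\gamma$, again contrary to tautness. Thus $K_1$ is reduced, and so is $K_2$.

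The cycle determines a properly embedded polygon in $P_K$. It has a side on each face belonging to $\gamma$ and an ideal corner at each cusp of $\gamma$. Let $M$ be the development of $P_K$, consisting of $N$ copies, and let $\Sigma$ be the union of the copies of the polygon. This surface is two-sided. It is $\pi_1$-injective because $\gamma$ is induced, so that the reflection group of the polygon embeds in that of $P_K$. Each copy of the polygon contributes $1-|\gamma|/4<0$ to its Euler characteristic. Hence $\Sigma$ is essential.

The polygon divides $P_K$ into pieces $Y_1,Y_2$, and we regard it as a face of both. The manifold $M'$ of Theorem~\ref{thm:ast} is a disjoint union of developments of these pieces, containing $2N$ copies of each. Therefore $\vol(K)\ge\|Y_1\|+\|Y_2\|$.

The piece $Y_i$ has the face structure of $P_{K_i}$, except that each newly created cusp appears as a quadrilateral face. These faces are disjoint by (R3). Their links are induced $4$-cycles, so they develop into incompressible tori. Cutting along these tori turns the quadrilaterals into ideal vertices. By Theorem~\ref{thm:norm}, $\|Y_i\|=\vol(K_i)$.
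\end{proof}

\subsection{Retriangulating a subdivided disc}
The barycentric subdivision $\sd(D)$ of a triangulation $D$ has a vertex for each simplex of $D$, and two of them are adjacent when one simplex contains the other. We call its vertices \emph{corners}, \emph{midpoints} and \emph{centers}, according to whether they stand for vertices, edges or triangles. The midpoint of an interior edge has degree four.

\begin{lemma}[Price of a retriangulation]\label{lem:retriangulate}
Let $r\in\{0,1,2\}$. For $1\le i\le r$, let $K_i$ be a reduced sphere containing $\sd(D_i)$, where $D_i$ is a triangulated disc all of whose midpoints are cusps of $K_i$. Let $A$ be a triangulated sphere with $r$ holes, bounded by the cycles $\partial D_i$. Form $K'$ by removing the interiors of the discs $\sd(D_i)$ and gluing in $\sd(A)$. If $K'$ is reduced, then
\[
\vol(K')\le\sum_{i=1}^r\bigl(\vol(K_i)+\tri(D_i)\bigr)+\tri(A).
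\]
\end{lemma}
\begin{proof}
Glue the discs $D_i$ into the holes of $A$. This gives a sphere $Z$ made of triangles, possibly with parallel edges. The cone over $Z$ is a ball made of $\tri(A)+\sum_i\tri(D_i)$ tetrahedra.

Replace each tetrahedron by a regular ideal octahedron, which is right-angled and has volume one. Its six ideal vertices correspond to the edges of the tetrahedron. Four of its faces correspond to the triangles of the tetrahedron and four to the vertices, and every edge of the octahedron lies between faces of different kinds. Glue the octahedra along faces of the first kind, as the tetrahedra are glued. The center of each triangle of $D_i$ is an ideal triangular face of $P_{K_i}$. Glue it to the corresponding octahedron face. All gluings can be made by isometries, since an isometry between ideal triangles can match their vertices in any prescribed way. Call the result $Y$.

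Along each side of a glued triangle, two right angles add up to a straight angle. So the faces belonging to one vertex of the cone merge into one totally geodesic face. The cross-section of an end is a row of rectangles between two parallel faces, and it is a rectangle or an annulus. In the second case the rectangles can all be scaled to the same width, so the row closes up by a Euclidean isometry and the end is complete. Hence the development of $Y$ is a complete hyperbolic manifold, and $\|Y\|$ equals the right side of the claimed inequality.

Topologically, $Y$ arises from a ball by removing neighborhoods of the vertices and edges of the cone, as well as the other ideal vertices of the $P_{K_i}$. Its annular ends belong to the edges of the cone that do not lie in $A$. Put these edges back. In the development this is a Dehn filling, so $\|Y\|$ does not increase. What we obtain is $P_{K'}$ with one open ball removed for each vertex of the cone that does not lie in $A$. Its development consists of developments of $P_{K'}$ joined along spheres. By additivity under connected sums, its value per copy is $\vol(K')$.
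\end{proof}

\section{Shells and the online algorithm}\label{sec:algorithm}
The online algorithm sees only one half of the sphere. We first show that reducedness does not depend on the other half.

\subsection{Shells and their fillings}
All polygons below have at least four vertices. A triangulated surface is \emph{chordless} if every edge with both ends on the boundary is a boundary edge. A \emph{filling} of a polygon $Q$ is a chordless triangulated disc with boundary $Q$. A \emph{shell} on $Q$ is a triangulated disc $S$ with boundary $\sd(Q)$ such that every boundary midpoint has degree three in $S$, and $S\cup\sd(T)$ is a reduced sphere for some filling $T$. The \emph{cusps of $S$} are its boundary midpoints and its interior vertices of degree four.

\begin{lemma}[Independence of the filling]\label{lem:filling}
Let $S_1,\dots,S_r$ be shells on disjoint polygons, where $r\ge0$, and let $A$ be a chordless triangulated sphere with $r$ holes bounded by these polygons. Then $K=S_1\cup\dots\cup S_r\cup\sd(A)$ is reduced. Its cusps are the midpoints of $A$ and the cusps of the shells.
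\end{lemma}
\begin{proof}
For each $i$ fix a reduced sphere $K_i=S_i\cup\sd(T_i)$. Call a vertex of $\sd(A)$ or $\sd(T_i)$ \emph{inner} if it is not on the boundary. Midpoints have degree four in $K$, and centers and inner corners have degree at least six. A boundary corner lies in at least two triangles of $A$, so its degree is at least five. This identifies the cusps, and the same description holds in $K_i$. Two adjacent cusps of $K$ would lie in one shell $S_i$ and be adjacent cusps of $K_i$. So (R3) holds, and all degrees are at least four.

Let $C$ be a $3$-cycle or an induced $4$-cycle of $K$. Suppose first that $C$ has no inner vertex. Then it lies in one shell $S_i$, and in $K_i$ it bounds a triangle or is the link of a cusp. Every triangle of $\sd(T_i)$ contains a center, and so does the link of every midpoint. Hence the triangle, or the cusp with its four triangles, lies in $S_i$ and is also present in $K$.

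Suppose next that all edges of $C$ lie in $\sd(A)$. A $3$-cycle is a chain of three simplices and bounds a triangle. An induced $4$-cycle consists of two incomparable simplices, both contained in each of two other incomparable simplices. These must be the ends of an edge and the two triangles on it, so $C$ is the link of a midpoint.

In the remaining case, $C$ has an inner vertex and an edge outside $\sd(A)$. Its one or two inner vertices form a path between two boundary vertices. An inner vertex adjacent to a boundary vertex contains it as a simplex, so the largest inner vertex on this path contains both ends. As $A$ is chordless, it is the center $\tau$ of a triangle, and both ends belong to one subdivided boundary edge $a,\mu,b$ of some $S_i$. Let $\tau_i$ be the center of the triangle of $T_i$ on that edge. If $C$ were a $3$-cycle, then $ab$ would be an edge of $S_i$, and the cycle $a,\tau_i,b$ would violate (R1) in $K_i$. So $C$ is an induced $4$-cycle $a,\tau,b,w$ with $w\in S_i$. Then $a,\tau_i,b,w$ is an induced $4$-cycle of $K_i$, and it can only be the link of $\mu$. Hence $C$ is the link of $\mu$ in $K$.
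\end{proof}

\subsection{An access as a cut}\label{sec:update}
The state of the algorithm is a shell $S$ on a polygon $Q$ with marked vertices $p_0,\dots,p_n$ in cyclic order, no two of them consecutive. Initially $Q$ is the polygon $p_0,g_0,p_1,g_1,\dots,p_n,g_n$, and $S$ is the barycentric subdivision of the cone over $Q$. This is a shell by Lemma~\ref{lem:filling} with $r=0$.

An access to key $x$ is processed in three steps. Call the arc of $Q$ from $p_0$ forward to $p_x$ the \emph{left} arc, and the other arc the \emph{right} arc.
\begin{enumerate}
\item Among the shortest paths from $p_0$ to $p_x$ along edges of $S$, choose a path $\pi$ with as many cusps as possible. It may use boundary vertices.
\item Draw a new path $p_0,q,p_x$ outside $S$ and subdivide its two edges. Together with $\pi$ it forms a cycle $\gamma$. Cut along $\gamma$ and add the two caps. This leaves a disc $S^L$ bounded by the left arc and a copy $p_0^L,q^L,p_x^L$ of the new path, and a disc $S^R$ bounded by the right arc and a copy $p_0^R,q^R,p_x^R$.
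\item Take new vertices $p_0',p_x'$, and let the \emph{bridge} $B$ be the cone over the hexagon
\[
p_0',\ p_0^L,\ q^L,\ p_x',\ q^R,\ p_0^R.
\]
Glue $\sd(B)$ to $S^L$ along $p_0^Lq^L$ and to $S^R$ along $p_0^Rq^R$. The result is the new disc $S'$.
\end{enumerate}
The new polygon $Q'$ arises from $Q$ by the substitutions
\begin{equation}\label{eq:polygon}
p_0\ \longmapsto\ p_0^R,\,p_0',\,p_0^L,
\qquad
p_x\ \longmapsto\ p_x^L,\,q^L,\,p_x',\,q^R,\,p_x^R.
\end{equation}
The marks of $p_0$ and $p_x$ pass to $p_0'$ and $p_x'$. Every vertex of $\pi$ has two copies in $S'$ and every other vertex of $S$ has one, so
\begin{equation}\label{eq:growth}
|S'|\ge|S|+|\pi|.
\end{equation}

Call a filling of $Q$ \emph{ready for $x$} if it has an interior vertex $q$ whose neighbors on $Q$ are exactly $p_0$ and $p_x$. Such fillings exist; one is constructed in the proof of Lemma~\ref{lem:access}.

\begin{lemma}[The cycle is taut]\label{lem:taut}
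If $T$ is ready for $x$, then $\gamma$ is taut in $S\cup\sd(T)$. Moreover, $S'$ is a shell on $Q'$.
\end{lemma}
\begin{proof}
The sphere is reduced by Lemma~\ref{lem:filling}. All neighbors of $p_0$ in $S$ are midpoints or centers of the latest bridge, or of the initial cone. So $p_0$ is not adjacent to $p_x$, and $\gamma$ has at least six vertices. It is induced, because $\pi$ is a shortest path and the three other vertices of $\gamma$ have no neighbors in $S$ apart from their neighbors along $\gamma$.

Let $u\notin\gamma$ have nonadjacent neighbors $a,b$ on $\gamma$. Suppose $u\in S$. Then $a$ and $b$ lie on $\pi$, and since $\pi$ is shortest it contains a path $a,w,b$. If $u$ were a cusp, then $w$ would be one too, by the choice of $\pi$. By (R3) the cycle $a,w,b,u$ would be induced, and by (R2) it would be the link of a cusp adjacent to $u$. This contradicts (R3).

Suppose $u\notin S$. Then $u$ is a simplex of $T$ containing $a$ and $b$. The only edges of $T$ with both ends in $Q\cup\{q\}$ are those of $Q$ and the two edges $p_0q$ and $qp_x$, and no three of them form a triangle. So $u$ is a center, hence not a cusp, and $a,b$ are the ends of one of these edges. For $p_0q$ and $qp_x$, they are at distance two along $\gamma$. For an edge of $Q$, they are at distance two in $S$ and therefore along $\pi$. Thus $\gamma$ is taut.

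The path $p_0,q,p_x$ divides $T$ into chordless discs $T^L$ and $T^R$. The cut produces the spheres $S^L\cup\sd(T^L)$ and $S^R\cup\sd(T^R)$. By Lemma~\ref{lem:cut}, they are reduced and their midpoints are still cusps. So $S^L$ and $S^R$ are shells. For any filling $T'$ of $Q'$, the union $B\cup T'$ is a chordless annulus between their two polygons. Lemma~\ref{lem:filling} with $r=2$ shows that $S'\cup\sd(T')$ is reduced and that its boundary midpoints are cusps.
\end{proof}

\section{The potential and its change at an access}\label{sec:step}
Fix an offline algorithm, and let $G$ be its current search graph.

\subsection{A search graph as a filling}
Thicken $G$ as follows. Replace each nonterminal node of degree $d$ by a $3d$-gon. Replace each edge by a quadrilateral band, and attach the ends of the bands to every third side of the polygons, in the order given by the drawing. At terminal $i$ the band has a free end $a_ib_i$. A face of $G$ is now bordered by a cycle, or, if it touches the boundary circle, by a path from $b_i$ to $a_{i+1}$, with indices modulo $n+1$.

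Put a new vertex into every polygon, band and face, and join it to all vertices of the surrounding cycle or path. This gives a triangulated disc $\core(G)$. Its boundary is the cycle $a_0,b_0,f_0,\dots,a_n,b_n,f_n$, where $f_i$ is the new vertex in the face between terminals $i$ and $i+1$. This cycle does not depend on $G$.

We connect the core to $Q$ by a \emph{collar}. This is a triangulated annulus that contains the triangles $p_ia_ib_i$ and in which every interior edge joins $Q$ to the core. The initial collar consists of the triangles
\[
p_ia_ib_i,\qquad p_ib_ig_i,\qquad g_ib_if_i,\qquad g_if_ia_{i+1},\qquad g_ia_{i+1}p_{i+1}.
\]
When $Q$ changes by~\eqref{eq:polygon}, we replace the triangles $p_0a_0b_0$ and $p_xa_xb_x$ by
\begin{equation}\label{eq:collar}
\begin{gathered}
p_0^Rp_0'a_0,\qquad p_0'a_0b_0,\qquad p_0'p_0^Lb_0,\\
p_x^Lq^La_x,\qquad q^Lp_x'a_x,\qquad p_x'a_xb_x,\qquad p_x'q^Rb_x,\qquad q^Rp_x^Rb_x.
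\end{gathered}
\end{equation}
Every other triangle at $p_0$ or $p_x$ uses the copy on its own side.

The union $T$ of the collar and $\core(G)$ is a filling of $Q$. By Lemma~\ref{lem:filling}, we may define
\[
\Psi=\vol\bigl(S\cup\sd(T)\bigr).
\]
Suppose we retriangulate a disc inside $T$, keeping its boundary, and the result is again a filling. By Lemmas~\ref{lem:filling} and~\ref{lem:retriangulate}, the volume increases by at most the number of triangles removed plus the number added.

\subsection{An offline operation}
\begin{lemma}\label{lem:offline}
A local change of $G$ increases $\Psi$ by at most $O(1)$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the part of $\core(G)$ that comes from the nodes, edges and faces lying wholly inside the disc of the change. The drawing there is connected, so $\Omega$ is a disc, and it has $O(1)$ triangles. Its boundary alternates between ends of bands and paths of length at least two, each of which borders one face of $G$. The corresponding disc $\Omega'$ after the change has the same description, but its paths may have different lengths.

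First replace $\Omega$ by the cone over its boundary, with a new apex $z$. Consider one of the paths, and let $f$ be the vertex placed in the face that it borders. The triangles joining this path to $z$ and to $f$ form a disc bounded by a $4$-cycle. Retriangulate this disc so that the path has its new length. After doing so for every path, replace the cone at $z$ by $\Omega'$.

These are $O(1)$ retriangulations with $O(1)$ triangles each. They keep the complex simplicial and do not touch $Q$, so every intermediate complex is a filling.
\end{proof}

\subsection{Why the offline path pays for the online update}
\begin{lemma}\label{lem:access}
Suppose $G$ has a path of length $\ell$ from the root to terminal $x$. Processing an access to $x$ as in Section~\ref{sec:update}, with $G$ unchanged, increases $\Psi$ by at most $O(\ell)$.
\end{lemma}
\begin{proof}
We may assume that the path is simple. Let $D\subseteq T$ consist of the polygons and bands along it, together with the triangles $p_0a_0b_0$ and $p_xa_xb_x$. This is a disc with $O(\ell)$ triangles that meets $Q$ only in $p_0$ and $p_x$. Replace $D$ by the cone over its boundary, with apex $q$. The resulting filling $T^*$ is ready for $x$, and
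\[
\vol\bigl(S\cup\sd(T^*)\bigr)\le\Psi+O(\ell).
\]

By Lemmas~\ref{lem:taut} and~\ref{lem:cut}, cutting this sphere along $\gamma$ gives reduced spheres $K^L,K^R$ with
\[
\vol(K^L)+\vol(K^R)\le\vol\bigl(S\cup\sd(T^*)\bigr).
\]
The cut divides the cone into two discs $D^L$ and $D^R$, one in each sphere.

Let $D^+$ be $D$ with its two end triangles replaced as in~\eqref{eq:collar}. The bridge $B$ meets $D^+$ in the two paths $p_0^R,p_0',p_0^L$ and $q^L,p_x',q^R$. Hence $A=B\cup D^+$ is an annulus bounded by $\partial D^L$ and $\partial D^R$. Removing $\sd(D^L)$ and $\sd(D^R)$ and gluing in $\sd(A)$ joins $S^L$ and $S^R$ into $S'$, restores $\core(G)$, and installs the new collar. The result is therefore the reduced sphere that defines the new potential $\Psi'$. Lemma~\ref{lem:retriangulate} with $r=2$ gives
\[
\Psi'\le\vol(K^L)+\vol(K^R)+O(\ell).
\]
The three inequalities together prove the lemma.
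\end{proof}

Let $\Psi_t$ be the potential after both algorithms have served $t$ accesses. Recall that the offline algorithm uses $k_t$ operations for access $t$.

\begin{corollary}[The offline cost pays for every increase]\label{cor:step}
For each time $t$, we have $\Psi_t-\Psi_{t-1}\le O(k_t)$.
\end{corollary}
\begin{proof}
Let the online update take place when the offline pointer reaches terminal $x_t$. One operation increases the distance from the root to the pointer by at most $c$. For a local change, this is because we can follow the old path until it enters the disc and then continue inside the new connected drawing. So at that moment $G$ has a path of length at most $ck_t$ from the root to terminal $x_t$. Apply Lemma~\ref{lem:access} to the online update and Lemma~\ref{lem:offline} to each local change.
\end{proof}

\section{Initial and final potential values}\label{sec:endpoints}
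It remains to prove the first and last inequalities of~\eqref{eq:three}.

\begin{lemma}[Terminal bound]\label{lem:terminal}
At every time $t$, we have $\sum_{s\le t}|\pi_s|\le16\Psi_t+6$.
\end{lemma}
\begin{proof}
By~\eqref{eq:growth}, the shell has at least $\sum_{s\le t}|\pi_s|$ vertices. It is part of the reduced sphere that defines $\Psi_t$, so~\eqref{eq:size} applies.
\end{proof}

\begin{lemma}[Initial value]\label{lem:initial}
If the initial offline graph has $k_0$ nodes, then $\Psi_0=O(k_0)$.
\end{lemma}
\begin{proof}
The initial sphere is $\sd(A)$, where $A$ is the union of the cone over $Q$, the collar and the core. Since $k_0>n$, it has $\tri(A)=O(k_0)$. Apply Lemma~\ref{lem:retriangulate} with $r=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take an optimal offline algorithm, so that $\OPT(\sigma)=k_0+k_1+\dots+k_m$. Summing Corollary~\ref{cor:step} and using the two lemmas above gives
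\[
\sum_{t=1}^m|\pi_t|\le16\Psi_m+6=O(k_0+k_1+\dots+k_m).
\]
As $n<k_0$, Lemma~\ref{lem:accounting} yields $\ALG(\sigma)=O(\OPT(\sigma))$.

Each access adds $|\pi_t|+O(1)$ vertices to the shell, and a static tree shows that $\OPT(\sigma)=O(n+m\log n)$. So the shell has polynomial size. Each path $\pi_t$ is found by one shortest-path computation in it, and the implementation in the appendix is explicit.
\end{proof}

\begin{thebibliography}{DHIKP09}
\small
\bibitem[Ago03]{Ago03} I.~Agol. Small 3-manifolds of large genus. \emph{Geom. Dedicata}, 102:53--64, 2003.
\bibitem[And70]{And70} E.~M. Andreev. On convex polyhedra of finite volume in Lobachevskii space. \emph{Math. USSR Sbornik}, 12:255--259, 1970.
\bibitem[AST07]{AST07} I.~Agol, P.~A. Storm, and W.~P. Thurston. Lower bounds on volumes of hyperbolic Haken 3-manifolds. With an appendix by N.~Dunfield. \emph{J. Amer. Math. Soc.}, 20:1053--1077, 2007.
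\bibitem[Atk09]{Atk09} C.~K. Atkinson. Volume estimates for equiangular hyperbolic Coxeter polyhedra. \emph{Algebr. Geom. Topol.}, 9:1225--1254, 2009.
\bibitem[BCK03]{BCK03} A.~Blum, S.~Chawla, and A.~Kalai. Static optimality and dynamic search-optimality in lists and trees. \emph{Algorithmica}, 36:249--260, 2003.
\bibitem[BDL08]{BDL08} P.~Bose, K.~Dou\"ieb, and S.~Langerman. Dynamic optimality for skip lists and B-trees. In \emph{SODA}, 2008.
\bibitem[CHH$^+$26]{CHH26} P.~Chmel, B.~Haeupler, R.~Hlad\'ik, M.~Kouck\'y, A.~Roeyskoe, V.~Rozho\v{n}, O.~Sladk\'y, and R.~E. Tarjan. Splay trees are almost dynamically optimal. arXiv:2607.18498, 2026.
\bibitem[CKZ26]{CKZ26} C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979, 2026.
\bibitem[CQW26]{CQW26} Y.~Cao, H.~Qi, and H.~Wang. Wilber's funnel bound is not tight. arXiv:2611.37855, 2026.
\bibitem[Dav08]{Dav08} M.~W. Davis. \emph{The Geometry and Topology of Coxeter Groups}. Princeton University Press, 2008.
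\bibitem[DHIKP09]{DHIKP09} E.~D. Demaine, D.~Harmon, J.~Iacono, D.~Kane, and M.~P\u{a}tra\c{s}cu. The geometry of binary search trees. In \emph{SODA}, 2009.
\bibitem[DHIP07]{DHIP07} E.~D. Demaine, D.~Harmon, J.~Iacono, and M.~P\u{a}tra\c{s}cu. Dynamic optimality---almost. \emph{SIAM J. Comput.}, 37:240--251, 2007.
\bibitem[GM59]{GM59} E.~N. Gilbert and E.~F. Moore. Variable-length binary encodings. \emph{Bell System Tech. J.}, 38:933--967, 1959.
\bibitem[GPSW26]{GPSW26} Y.~Guo, S.~Pettie, D.~Skora, and C.~Wan. The Greedy binary search tree is non-trivially competitive. arXiv:2608.04410, 2026.
\bibitem[Gro82]{Gro82} M.~Gromov. Volume and bounded cohomology. \emph{Publ. Math. IH\'ES}, 56:5--99, 1982.
\bibitem[HM82]{HM82} S.~Huddleston and K.~Mehlhorn. A new data structure for representing sorted lists. \emph{Acta Inform.}, 17:157--184, 1982.
\bibitem[HMRT86]{HMRT86} K.~Hoffmann, K.~Mehlhorn, P.~Rosenstiehl, and R.~E. Tarjan. Sorting Jordan sequences in linear time using level-linked search trees. \emph{Inform. and Control}, 68:170--184, 1986.
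\bibitem[Ino08]{Ino08} T.~Inoue. Organizing volumes of right-angled hyperbolic polyhedra. \emph{Algebr. Geom. Topol.}, 8:1523--1565, 2008.
\bibitem[IP26]{IP26} J.~Iacono and A.~Pareek. Dynamically optimal weight-balanced binary search trees. arXiv:2610.29574, 2026.
\bibitem[Lew26]{Lew26} M.~Lewenstein. Greedy BST is $O(\log\log n)$-competitive. arXiv:2611.35169, 2026.
\bibitem[Som81]{Som81} T.~Soma. The Gromov invariant of links. \emph{Invent. Math.}, 64:445--454, 1981.
\bibitem[ST85]{ST85} D.~D. Sleator and R.~E. Tarjan. Self-adjusting binary search trees. \emph{J. ACM}, 32:652--686, 1985.
\bibitem[STT88]{STT88} D.~D. Sleator, R.~E. Tarjan, and W.~P. Thurston. Rotation distance, triangulations, and hyperbolic geometry. \emph{J. Amer. Math. Soc.}, 1:647--681, 1988.
\bibitem[Thu79]{Thu79} W.~P. Thurston. \emph{The Geometry and Topology of Three-Manifolds}, Chapter~6. Princeton lecture notes, 1979.
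\bibitem[Wil89]{Wil89} R.~Wilber. Lower bounds for accessing binary search trees with rotations. \emph{SIAM J. Comput.}, 18:56--67, 1989.
\end{thebibliography}

\appendix
\section{Omitted proofs}

\subsection*{Proof of Lemma~\ref{lem:accounting}}
We store the edges around each vertex in a circular level-linked tree, as in~\cite{HMRT86}, with the rebalancing analysis of~\cite{HM82}. We go through the operations because they must be realized by local changes of a plane graph.

\begin{proof}
A \emph{pyramid} consists of concentric cycles, called levels $0,\dots,h$. Level $0$ is outermost, and its nodes are the \emph{ports}. The nodes of each level $i<h$ are divided into consecutive groups of size between $2$ and $7$, and each group is joined to its own parent on level $i+1$. The top level has at most $7$ nodes, and at least $2$ if $h>0$. Degrees and inner faces have bounded size, and a node on level $i$ has at least $2^i$ ports below it.

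\emph{Inserting a port.} We restore the bounds on group sizes by the following local changes. A node with $8$ children is divided into two nodes with $4$ each. A node with one child takes two children from a neighbor on its level if that neighbor has $7$, and is otherwise absorbed by that neighbor. A division or absorption may make the parent illegal in turn. A top level with $8$ nodes receives two parents, and a top level $h>0$ with one node is removed.

Assign credit $2$ to each node with two children and credit $1$ to each node with seven. In a cascade of repairs, every division or absorption after the first releases at least one unit of credit. So a cascade has amortized cost $O(1)$, including the return of the pointer. The same holds for inserting a port next to the pointer.

\emph{Splitting a pyramid.} Suppose two positions on level $0$ divide the ports into arcs of sizes $a,b\ge1$, and the pointer is at one of them. Let $j$ be the lowest level on which one of the arcs contains all ports of no node, and call that arc \emph{minor}. If there is no such level, put $j=h+1$ and call either arc minor. Then $j\le1+\log_2\min(a,b)$. At most $14$ nodes of level $j-1$ have ports in the minor arc, so the pointer can reach the other position in $O(j)$ moves.

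Working upward below level $j$, divide each node that has ports in both arcs into one node for each arc. There are at most two such nodes per level. Detach the minor nodes of level $j-1$ from their parents, if any. Then work downward. On each level exactly two cycle edges run between the arcs, and we replace them by two edges that close each arc into its own cycle. The two old edges lie on a common face of bounded size, namely the face between the parts that are already separated. So each replacement is a local change. On level $0$ we leave one temporary edge between the two cycles.

Give the minor part a new top level if it needs one. Each level now has $O(1)$ illegal nodes, which we repair from the top down. The result is two pyramids, at amortized cost $O(1+\log\min(a,b))$.

\emph{Serving an access.} Represent each vertex of $S$ by a pyramid with one port per incident edge, in cyclic order, and join the two ports of every edge. Attach terminal $i$ to an extra port of $p_i$. Initially this search graph has $O(n)$ nodes.

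Let $\pi=(w_0,\dots,w_k)$. Start by subdividing the root's terminal edge with the two caps: join them to each other and to adjacent ports of $w_0$, and attach the root to the edge between them. Now process the vertices of $\pi$ in order. Before $w_i$ is processed, for $i\ge1$, all earlier vertices have been doubled and joined to their caps, and the two copies of $w_{i-1}$ are joined to adjacent ports of $w_i$. These two copies, the caps and $w_i$ surround a face of bounded size.

Insert a port next to the port of the outgoing edge of $w_i$, which for $i=k$ is the terminal edge. Split the pyramid between the two incoming ports and between the two outgoing ports. In each half, the incoming and the outgoing port are now neighbors. So $O(1)$ insertions and local changes join each half to its cap, double the outgoing edge if $i<k$, and remove the temporary edge. For $i=k$ the temporary edge stays until the final step, and the pointer visits terminal $x$.

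In the cyclic order at each cap, the edge to the other cap lies between the edges to the copies of $p_0$ and $p_x$. Hence all places still to be changed are within bounded distance of the pointer. With $O(1)$ further insertions and local changes, we add the two copies of the path through $q$ and the bridge, and move the two terminals to $p_0'$ and $p_x'$. Ports that lose an edge are reused for the new edges. The graph now represents $S'$.

\emph{Total cost.} An access costs $O(|\pi|)$ amortized, plus $O(\log\min(a,b))$ for each split. Consider the sum of $d-\log_2d$ over all pyramids, where $d$ is the number of ports. It is nonnegative and initially $O(n)$. A new port raises it by at most one. A split changes it by
\[
-\log_2\frac{ab}{a+b}\le1-\log_2\min(a,b).
\]
So the logarithmic terms add up to $O(n+\sum_t|\pi_t|)$.
\end{proof}

\subsection*{Proof of Corollary~\ref{cor:uses}}
\begin{proof}
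Simulate the algorithm of Theorem~\ref{thm:main}. A local change alters the distance between two terminals by at most $c$, since the drawing inside its disc is connected both before and after. Hence, just before an access to $x$, the distance $d_x$ from the root to terminal $x$ is at most a constant times the cost of that access.

For the first task, maintain a group-valued flow on the edges, in which each terminal $y\ge1$ emits the $y$th element and the root absorbs the total. An increment at $x$ is sent along a shortest path from terminal $x$ to the root. By planarity, the sum of the elements before $x$ is the net flow entering this path from the side that contains terminals $1,\dots,x-1$, and the $x$th element is the flow on its terminal edge. Both operations take $O(d_x)$ additions and subtractions. After a local change, $O(1)$ more restore the flow along a spanning tree of the new drawing.

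For the second task, at most $c^d$ terminals are at distance $d$ from the root, so the weights $(2c)^{-d_y}$ sum to at most one. The alphabetic code of Gilbert and Moore~\cite{GM59} for these weights identifies the requested key $x$ with $O(d_x)$ comparisons. We then pass the access to the simulated algorithm.
\end{proof}

\end{document}
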